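\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\UU}{\mathbb U}
\newcommand{\Ann}{\mathbb A}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title{Plane bipolar orientations and the Liouville metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Choose a plane bipolar orientation with $n$ edges at random, either uniformly or with its face degrees restricted to a finite set, and forget the directions of the edges. We prove that the resulting map, equipped with its rescaled graph distance, converges in the Gromov--Hausdorff--Prokhorov sense to the Liouville quantum gravity sphere of parameter $\sqrt{4/3}$. The limit does not depend on the face degrees. In particular, the diameter is of order $n^{1/d}$ up to a slowly varying factor, where $d$ is the dimension of this sphere.

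We start from the encoding of bipolar orientations by quadrant walks, due to Kenyon \emph{et al.} A local limit theorem shows that subsequential limits of the graph distance are local functions of the limiting surface, up to independent noise. We then prove that such a limit is a multiple of the Liouville metric as soon as it is bounded above by one. An induction on the scale provides this bound.
\end{abstract}
\maketitle

%=====================================================
\section{Introduction}
%=====================================================

Draw a connected multigraph in the plane without crossings, and identify two drawings when an orientation-preserving homeomorphism carries one to the other. The result is a \emph{planar map}. Large random maps serve as discrete models of two-dimensional quantum gravity, and a central problem is to describe them as metric spaces. Le Gall~\cite{LG} and Miermont~\cite{Mi} solved it for uniform quadrangulations, which converge to the Brownian sphere once distances are divided by $n^{1/4}$. When a map is weighted by the number of structures of some kind that it carries, the limit is expected to be a different surface. The candidates are the \emph{Liouville quantum gravity} spheres, indexed by a parameter $\gamma$, whose metrics were constructed in~\cite{DDDF,GM}.

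The structure considered here is a \emph{bipolar orientation}: the edges are directed so that there is no directed cycle, only one source and only one sink, and these two vertices lie on the outer face. Tutte~\cite{Tutte} counted these objects on triangulations, and Baxter~\cite{Baxter} on general maps. Bousquet-M\'elou, Fusy and Raschel~\cite{BFR} counted them for any finite set of face degrees, and found the same polynomial correction $n^{-4}$ in all cases. They also recorded the expectation that the diameter grows like $n^{1/d}$, for an exponent $d$ between $2.8$ and $3.3$.

Several results point to the value $\gamma=\sqrt{4/3}$. Kenyon, Miller, Sheffield and Wilson~\cite{KMSW} encoded bipolar orientations by walks in a quadrant, and showed that these walks converge to the Brownian excursion that encodes the $\sqrt{4/3}$-sphere. This says nothing directly about distances. Using a strong coupling due to Gwynne, Holden and Sun~\cite{GHS}, Ding and Gwynne~\cite{DG} proved that balls of radius $r$ in the infinite map contain $r^{d+o(1)}$ vertices. Borga and Gwynne~\cite{BG} determined the exponents of \emph{directed} distances in triangulations. For other models, there has been much progress this year. The preprint~\cite{OAI} establishes metric limits for spanning-tree and Fortuin--Kasteleyn maps, which correspond to $\sqrt2\le\gamma<2$. Holden~\cite{H} and Holden and Yu~\cite{HY} obtain the limits of conformal embeddings of spanning-tree maps. Bipolar orientations lie outside this range of $\gamma$, and we use none of these three papers.

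In this paper, we determine the metric scaling limit of bipolar orientations (precise statements are given in Section~\ref{sec:results}). Let $M_n$ be a random bipolar orientation with $n+1$ edges and outer degree~$2$. It may be a triangulation, a quadrangulation, a map with any finite set of weighted face degrees, or a uniform orientation. Then, for a sequence $b_n=n^{1/d+o(1)}$,
\[
 \bigl(M_n,\ b_n^{-1}\,\mathrm{dist}\bigr)\ \longrightarrow\ \text{the unit-area $\sqrt{4/3}$-Liouville sphere.}
\]
Thus the universality found in the enumeration extends to the whole metric space.

\medskip
The proof compares an unknown subsequential limit $\rho$ of the graph distance with the Liouville metric $D$, and borrows several ideas from the theory of $D$. Comparing two metrics by means of good annuli comes from~\cite{GMloc,DGup}. Considering the optimal Lipschitz constant, and forcing a geodesic through a shortcut with a bump function, is the strategy of Gwynne and Miller's uniqueness theorem~\cite{GM}. Counting such modifications with the Cameron--Martin formula comes from~\cite{DGuniq}.

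These works deal with metrics that are known to be non-degenerate and to transform explicitly when a function is added to the field. We know neither property for $\rho$. Three ingredients replace them: a locality property derived from the encoding walk, a one-sided version of the uniqueness argument based on a first moment, and an induction on the scale.

\medskip\noindent{\bf Outline of the paper.}
We recall the bijection with walks in Section~\ref{sec:KMSW}, and state our results in Section~\ref{sec:results}. Subsequential limits are constructed in Section~\ref{sec:limits}, and their locality is proved in Section~\ref{sec:local}. Section~\ref{sec:compare} gives criteria for comparing them with $D$. In Section~\ref{sec:rigid} we show that an upper bound forces equality. We complete the proof in Section~\ref{sec:proof}, and end with some comments in Section~\ref{sec:final}.

%=====================================================
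\section{The Kenyon--Miller--Sheffield--Wilson bijection}\label{sec:KMSW}
%=====================================================

We follow the presentation of~\cite[Sec.~2]{BFR}. A \emph{tandem walk} $S_k=(X_k,Y_k)$ has \emph{SE steps} $(1,-1)$ and \emph{face steps} $(-i,j)$, with $i,j\ge0$. The \emph{level} of a face step is $i+j$.

The walk builds an oriented map, starting from a single edge $e_0$. Each step designates a new edge $e_k$, which lies on the current right boundary. We call $k$ the \emph{time} of $e_k$.
\begin{itemize}
\item If the $k$th step is a SE step, then $e_k$ is the boundary edge just above $e_{k-1}$, created if necessary. The vertex between them receives the time $k$.
\item If it is $(-i,j)$, we glue a face with $i+1$ left edges and $j+1$ right edges. Its left side is glued to $e_{k-1}$ and to the $i$ boundary edges below it, which are created if necessary. Its lowest right edge is $e_k$. The face receives the time $k$.
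\end{itemize}
This construction restricts to a bijection between walks of length $n$ from $(0,0)$ to $(0,0)$ in the quadrant, called \emph{excursions}, and bipolar orientations with $n+1$ edges and outer degree $2$. A face step of level $r$ gives a face of degree $r+2$~\cite{KMSW}.

The construction never identifies existing vertices. Hence the part of the walk between times $i$ and $j$ builds a connected submap $G_{i,j}$ of the whole map. It consists of $e_i,\dots,e_j$ and of the faces with times in $(i,j]$. A two-sided walk builds an infinite map, the union of the $G_{-k,k}$.

\begin{Lemma}\label{lem:inc}
The vertices and faces incident to $e_k$ have the following times, whenever the sets involved are non-empty:
\begin{align*}
\text{lower endpoint: }&\max\{l\le k: X_{l-1}<X_k\},& \text{right face: }&\min\{l>k:X_l\le X_k\},\\
\text{upper endpoint: }&\min\{l>k:Y_l<Y_k\},& \text{left face: }&\max\{l\le k:Y_{l-1}\le Y_k\}.
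\end{align*}
\end{Lemma}
\begin{proof}
After $k$ steps, label $e_k$ and the boundary edges below it by $X_k,X_k-1,\dots$ Label the upper endpoint of $e_k$ and the boundary vertices above it by $Y_k,Y_k-1,\dots$ Both operations preserve the labels of the objects that remain in these two lists. The four formulas then record the steps at which the relevant label enters or leaves its list.
\end{proof}

%=====================================================
\section{Distances in large bipolar orientations}\label{sec:results}
%=====================================================

\subsection{Preliminaries}

\subsubsection{Random orientations and random walks}
Give each inner face of degree $r+2$ a weight $w_r\ge0$. We assume that either $w_r=1$ for all $r\ge 0$, or only finitely many weights are non-zero and $w_r>0$ for some $r\ge1$. Let $\iota=\gcd\{r+2:w_r>0\}$. For large $n$ with $\iota\mid 2n$, let $M_n$ be a bipolar orientation with $n+1$ edges and outer degree $2$, chosen with probability proportional to the product of its face weights.

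Define $\alpha>0$ by $\alpha^2=\sum_r\binom{r+1}2w_r\alpha^{-r}$. Let $S$ be the random walk in which the SE step has probability proportional to $\alpha^2$, and each face step of level $r$ has probability proportional to $w_r\alpha^{-r}$. Its steps are centred, with exponential moments and correlation $-1/2$. The position $S_k$ satisfies $X_k-Y_k\equiv 2k \bmod\iota$, and the local limit theorem holds on this coset. Reversing time amounts to exchanging the two coordinates. The map $M_n$ is encoded by $S$ conditioned to be an excursion.

Let $\tau$ be the exit time from the quadrant. Then
\begin{equation}\label{eq:cone}
\begin{gathered}
\PP(\tau>n)\asymp n^{-3/2},\qquad \PP(\tau>n,\ S_n=0)\asymp n^{-4}\quad(\iota\mid 2n),\\
n^{5/2}\,\PP(\tau>n,\ S_n=x)=g(x/\sqrt n)+o(1),
\end{gathered}
\end{equation}
uniformly for $x$ in the relevant coset, where $g$ is bounded and continuous. See~\cite[Sec.~8]{BFR} for finitely many weights, and~\cite[Thms.~1, 5, 6]{DW} for the uniform case, which is aperiodic. The rescaled excursion converges uniformly, in law, to the Brownian excursion in the quadrant~\cite{DuW,KMSW}.

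\subsubsection{Liouville quantum gravity}
Set $\gamma=\sqrt{4/3}$ and $Q=2/\gamma+\gamma/2>2$, and let $d=d_\gamma$ be the exponent defined in~\cite{DG}. We write GFF for the Gaussian free field. We rely on the following results.

\smallskip\noindent{\bf (L1) The metric}~\cite{DDDF,GM,DFGPS}.
A GFF-like field $h$ defines an area measure and a length metric $D=D_h$ that induces the usual topology. The metric $D(\cdot,\cdot;U)$, obtained by using only paths in an open set $U$, is determined by $h|_U$. Adding a continuous function $f$ to $h$ multiplies the area element by $e^{\gamma f}$ and the length element by $e^{\gamma f/d}$. In particular, adding
\[
\sigma:=\gamma^{-1}\log 2
\]
doubles areas and multiplies distances by $2^{1/d}$. Both objects are covariant under the changes of coordinates $h\mapsto h(r\cdot+z)+Q\log|r|$, simultaneously for all $r$ and $z$~\cite{Dev}. For the GFF, internal distances between fixed points have finite mean. Moreover, there are $\chi,\chi'>0$ such that, on any compact set and for some finite random $A$,
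\begin{equation}\label{eq:holder}
A^{-1}|x-y|^{\chi'}\le D(x,y)\le D\bigl(x,y;B(x,2|x-y|)\bigr)\le A|x-y|^\chi .
\end{equation}

\noindent{\bf (L2) Independence across annuli}~\cite[Lem.~3.1]{GMloc}, see also~\cite{MQ}.
Let $r_k=r_0100^{-k}$. Let $F_k$ be an event determined by a whole-plane GFF, modulo additive constants, on $\{r_k/100<|z|<r_k/2\}$. For all $a,\delta>0$, if the probabilities of the $F_k$ are close enough to $1$, then the probability that more than $\delta K$ of $F_1,\dots,F_K$ fail is $O(e^{-aK})$.

\smallskip\noindent{\bf (L3) Two surfaces}~\cite{DMS,AHS}.
The \emph{quantum cone} is a surface parametrized by $\CC$, whose law is invariant under adding a constant to the field. For each $\ell\in\ZZ$ it has a \emph{level-$\ell$ embedding}, namely the circle-average embedding at height $\ell\sigma$. In the unit disc, the field is then $h^0-\gamma\log|\cdot|+\ell\sigma$, where $h^0$ is a whole-plane GFF with zero mean on the unit circle. The law of $h-\ell\sigma$ does not depend on $\ell$. As $\ell\to\infty$, these unit discs exhaust the surface.

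The \emph{unit-area quantum sphere} $\mathbb S$ can be embedded with three marked points at $0,1,\infty$. On small discs avoiding them, the law of its field is absolutely continuous with respect to that of a GFF. On both surfaces, $D$ is a geodesic metric that induces the usual topology.

\smallskip\noindent{\bf (L4) Mating of trees}~\cite{DMS,GHMS,MS19}.
On either surface, let $\eta$ be an independent space-filling SLE$_{12}$ from $\infty$ to $\infty$, parametrized by area. Its boundary length process $Z=(Z^1,Z^2)$ has correlation $-1/2$. It is a two-sided Brownian motion for the cone, and an excursion of duration $1$ in the quadrant for the sphere. It determines the decorated surface. Its increments on an interval $J$ are determined, covariantly, by $\eta|_J$ and the field near $\eta(J)$.

Write $s\sim_i t$ if $Z^i(s)=Z^i(t)$ is the minimum of $Z^i$ between $s$ and $t$. Then $\eta(s)=\eta(t)$ if and only if $s$ and $t$ are joined by a chain of such relations. No point is visited more than three times, and for fixed $t$ the point $\eta(t)$ is almost surely visited once. On the cone, the image of a compact interval $J$ is a closed Jordan domain, whose interior is visited only during $J$. See~\cite[Sec.~8]{DMS} and~\cite{GHM}.

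\smallskip\noindent{\bf (L5) Strands}~\cite{MS17}, \cite[Sec.~2]{GMS}.
A \emph{strand} of $\eta$ in an open set $U$ is its restriction to a component of $\eta^{-1}(U)$, viewed as an oriented curve without parametrization. The unparametrized curve $\eta$ is a function of a second whole-plane GFF $\hat h$, independent of $h$ and defined modulo a fixed period. The restriction of $\hat h$ to any neighbourhood of $\overline U$ determines the unordered set of strands in $U$.

\smallskip\noindent{\bf (L6) Volume growth}~\cite[Thm.~1.6]{DG}.
In the infinite map built from the two-sided walk $S$, the ball of radius $r$ around the root has $r^{d+o(1)}$ vertices, almost surely.

\subsection{The scaling limit}
We rescale the walk by setting $Z_n(t)=c\,n^{-1/2}S_{\lfloor nt\rfloor}$, with the constant $c$ chosen so that the covariances match those of $Z$. Let $\mathrm{dist}_n(s,t)$ be the graph distance in $M_n$, ignoring directions, between the lower endpoints of $e_{\lfloor ns\rfloor}$ and $e_{\lfloor nt\rfloor}$. Finally, let
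\[
b_n=\frac{\EE\diam(M_n)}{\EE\diam(\mathbb S,D)} .
\]
The proof will show that the denominator is finite.

\begin{Theorem}\label{thm:main}
As $n\to\infty$ with $\iota\mid2n$,
\[
\Bigl(Z_n,\ \bigl(b_n^{-1}\mathrm{dist}_n(s,t)\bigr)_{s,t\in[0,1]}\Bigr)\longrightarrow
\Bigl(Z,\ \bigl(D(\eta(s),\eta(t))\bigr)_{s,t\in[0,1]}\Bigr)
\]
in law for the uniform topology, where the right-hand side refers to the unit-area $\sqrt{4/3}$-quantum sphere. The vertex set of $M_n$, with its graph distance divided by $b_n$ and its uniform probability measure, converges to this sphere in the Gromov--Hausdorff--Prokhorov topology. Moreover, $b_{n'}/b_n\to\lambda^{1/d}$ whenever $n'/n\to\lambda\in(0,\infty)$.
\end{Theorem}

\begin{Corollary}\label{cor:diam}
We have $b_n=n^{1/d+o(1)}$, and $\diam(M_n)/b_n$ converges in law, with all its moments, to the diameter of the sphere. This statement and the Gromov--Hausdorff--Prokhorov convergence also hold for a uniform bipolar orientation with $n-1$ edges and arbitrary outer degree, with the sequence $b_n$ of the case $w_r\equiv 1$.
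\end{Corollary}

\begin{remarks}
{\bf 1.} The limit is homeomorphic to the $2$-sphere, and has Hausdorff dimension $d$~\cite{GP}. The weights affect only the normalization $b_n$.

\smallskip\noindent{\bf 2.} The convergence is joint with that of the walk. Hence the rescaled walk asymptotically determines all macroscopic distances in the map.
\end{remarks}

%=====================================================
\section{Subsequential limits}\label{sec:limits}
%=====================================================

Until Section~\ref{sec:finite}, the walk $S$ is two-sided and unconditioned, and we work in the infinite map that it builds.

\subsection{The size of a piece}
For $k\le l$, let $\delta(k,l)$ be the distance \emph{in $G_{k,l}$} between the lower endpoints of $e_k$ and $e_l$. Set
\[
\Delta(i,j)=\max_{i\le k\le l\le j}\delta(k,l).
\]
Both functions are subadditive, and depend only on the steps taken in the interval considered. Let $a_m$ be the least positive integer such that $\PP(\Delta(0,m)>a_m)\le1/2$. This sequence is nondecreasing.

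\begin{Lemma}\label{lem:mom}
We have $a_m\ge m^{1/d-o(1)}$ and $a_{2m}\le Ca_m$. For every $p\ge1$,
\[
\|\Delta(0,m)\|_p\le C_p\,a_m .
\]
\end{Lemma}
\begin{proof}
The lower endpoints of $e_0,\dots,e_m$ lie within distance $\Delta(0,m)$ of the root, and include one vertex for each SE step. The first claim thus follows from (L6) and the law of large numbers.

For the moments we use a renewal argument, as in Hoffmann-J{\o}rgensen's inequality. Let $t_0=0$, and let $t_{i+1}$ be the first $j$ such that $\Delta(t_i,j)>a_m$. The number $N$ of indices $i\ge1$ with $t_i\le m$ satisfies $\PP(N\ge k)\le2^{-k}$. Cutting at the times $t_i-1$ and $t_i$ gives
\[
\Delta(0,m)\le(N+1)a_m+N\max_{1\le j\le m}\delta(j-1,j).
\]
Now $\delta(j-1,j)$ is at most the $\ell^1$-norm of the $j$th step. So the maximum is $O(\log m)=o(a_m)$ in every $L^p$. This proves the moment bound. The bound on $a_{2m}$ follows by subadditivity and Markov's inequality.
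\end{proof}

\subsection{The limiting pseudo-metric}
Set $\beta=1/(2d)$. A sequence of integers $n\to\infty$ is \emph{tame} if the limit
\[
a(s)=\lim a_{\lfloor sn\rfloor}/a_n
\]
exists for every $s\in2^{\ZZ}$, and satisfies $a(s)\le Cs^\beta$ for $s\le1$. The constant may depend on the sequence. We fix a tame sequence for the rest of this section and the next three.

Let $J,J'$ be compact rational intervals, and let $T$ be a finite union of such intervals. Consider the paths that use only edges with times in $nT$, and join an edge with time in $nJ$ to an edge with time in $nJ'$. Let $\mathbf d_n(J,J';T)\in[0,\infty]$ be their minimal length, divided by $a_n$. We call $\mathbf d_n$ the \emph{distance array}.

After extracting a subsequence, $Z_n$, $\mathbf d_n$ and the variables $\Delta(nJ)/a_n$ converge jointly in law, to limits $Z$, $\mathbf d$ and $\Delta(J)$. By Skorokhod's theorem we may assume that they converge almost surely. We may also assume that the largest step in each range $[-tn,tn]$ is $o(a_n)$. For $|J|\in2^{\ZZ}$, Lemma~\ref{lem:mom} gives
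\begin{equation}\label{eq:mom}
\|\Delta(J)\|_p\le C_p\,a(|J|).
\end{equation}
Take $p>1/\beta$ and apply the Borel--Cantelli lemma. Almost surely, $\Delta(J)\to0$ as $|J|\to0$, uniformly over the intervals $J$ in any bounded set.

Let $(h,\eta)$ be the decorated cone encoded by $Z$, with an independent uniform rotation. The \emph{position} of the edge $e_k$ is $\eta(k/n)$.

\begin{Lemma}\label{lem:pos}
Almost surely, the following holds.
\begin{enumerate}
\item[(i)] The positions of two edges that share a vertex or a face differ by $o(1)$, locally uniformly.
\item[(ii)] If the positions of two edges tend to the same point $x$, then these edges are joined by paths of length $o(a_n)$ whose positions tend uniformly to $x$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(i) Let $k/n\to s$, and let $l$ be the time of a vertex or face incident to $e_k$. By Lemma~\ref{lem:inc}, $l/n$ is bounded, and each of its limit points $t$ satisfies $s\sim_1t$ or $s\sim_2t$. Hence $\eta(s)=\eta(t)$.

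(ii) We may assume that the rescaled times of the two edges converge, to $s\le t$ say. If $s=t$, we use a path in $G_{k,l}$, together with (i) and the smallness of $\Delta(J)$ on short intervals.

Otherwise, by (L4), we may assume that $s\sim_1t$; the case of $\sim_2$ is symmetric. Since the local minima of Brownian motion are distinct, we may also assume that $Z^1>Z^1(s)$ on $(s,t)$. Choose an integer height that is slightly above $Z^1(s)$ after rescaling. Let $k$ be the last time before $n(s+t)/2$, and $l$ the first time after it, at which $X$ is at most this height. As $X$ increases by at most $1$ per step, $X_k$ equals this height. So the right face of $e_k$ has time $l$, and also contains $e_l$. Its degree is $o(a_n)$. The times $k/n$ and $l/n$ are as close to $s$ and $t$ as we wish, and we conclude by the first case.
\end{proof}

For an open set $U$ and $x,y\in U$, define
\[
\rho(x,y;U)=\inf\ \liminf_n |\pi_n|/a_n .
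\]
The infimum is over sequences of paths $\pi_n$ whose positions stay in one compact subset of $U$, and whose end positions tend to $x$ and $y$. If $x=\eta(s)$ and $y=\eta(t)$, Lemma~\ref{lem:pos} gives
\begin{equation}\label{eq:rho}
\rho(x,y;U)=\inf_{T\subset\eta^{-1}(U)}\ \sup_{J,J'}\ \mathbf d(J,J';T),
\end{equation}
where $J$ and $J'$ range over neighbourhoods of $s$ and $t$. In particular, replacing $\liminf$ by $\limsup$, or passing to a subsequence, does not change $\rho$.

By Lemma~\ref{lem:pos} again, $\rho(\cdot,\cdot;U)$ is a finite continuous pseudo-metric when $U$ is connected. If $\eta(J)\subset U$, then $\eta(J)$ has diameter at most $\Delta(J)$ for this pseudo-metric. At this stage, $\rho$ might vanish between distinct points, and might not be a function of $Z$.

We write $\rho_U$ for the family of all $\rho(\cdot,\cdot;V)$ with $V\subset U$ open. An inequality such as ``$\rho\le CD$ in $U$'' means that almost surely $\rho(\cdot,\cdot;V)\le CD(\cdot,\cdot;V)$ for all these $V$. For a closed set $R$, we let $\rho(x,y;R)$ be the supremum of $\rho(x,y;V)$ over the open sets $V\supset R$.

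%=====================================================
\section{Locality}\label{sec:local}
%=====================================================

A small region of the plane may be visited at several distant times. The way in which the corresponding pieces of the map are glued depends on the exact increments of the walk between these times. The next proposition shows that this creates no long-range dependence in the limit.

\begin{Proposition}\label{prop:local}
The following holds for bounded open sets.
\begin{enumerate}
\item[(i)] If $U_1,\dots,U_m$ have disjoint closures, then $\rho_{U_1},\dots,\rho_{U_m}$ are conditionally independent given $(h,\eta)$.
\item[(ii)] If $\overline U\subset U'$, then the conditional law of $\rho_U$ given $(h,\eta)$ is a measurable function of $h|_{U'}$ and of the set of strands in $U'$. This function is the same in every embedding, and commutes with affine changes of coordinates.
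\end{enumerate}
\end{Proposition}

\begin{proof}
\emph{Charts.} A \emph{chart} consists of positive rational numbers $s_1,\dots,s_m$ and, for each index $i$, two ordered lists of other indices, called its $X$-list and its $Y$-list.

Given a chart and $m$ walks of lengths $\lfloor ns_i\rfloor$, with prescribed starting points, we define a graph by imitating Lemma~\ref{lem:inc}. To find the lower endpoint of an edge of the $i$th walk, we search backwards for a smaller value of $X$. We search first in the $i$th walk, and then in the walks of its $X$-list, in the order of that list. For the upper endpoint we search forwards for a smaller value of $Y$, using the $Y$-list. An edge is discarded if a search fails.

This graph has a distance array, defined as before. Call $X$-\emph{groups} the connected components of the relation defined by the $X$-lists, and define $Y$-groups similarly. The graph is unchanged if we translate the $X$-coordinates of all walks of an $X$-group by the same integer, and likewise for $Y$.

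Consider the \emph{reference measure} under which the $m$ walks are independent, have the step distribution of $S$, and have starting points distributed according to the counting measure on $\{X\equiv Y \bmod\iota\}$. There are countably many charts. So, after a further extraction, the normalized joint measure of the rescaled walks and of the array converges vaguely for every chart.

In the limit, the paths $\omega_1,\dots,\omega_m$ are Brownian, with Lebesgue-distributed starting points. The array has a conditional law $\kappa(\omega_1,\dots,\omega_m)$. Translations of a group by multiples of $\iota$ preserve both the reference measure and the array. Hence $\kappa$ has a version that depends only on the increments of the paths and on the differences of starting heights within each group.

\smallskip\emph{Pieces of the true walk.} Fix disjoint compact intervals $J_1,\dots,J_m$ of lengths $s_1,\dots,s_m$, in any chronological order. Consider the restrictions of $S$ to the intervals $nJ_i$, with starting times rounded to multiples of $\iota$. Up to a global translation, their law has a density with respect to the reference measure. This density is the product of the transition probabilities across the gaps. By the local limit theorem, after normalization it converges uniformly to a continuous function of the rescaled endpoints. Given the pieces, the rest of $S$ consists of bridges and free walks, which converge to their Brownian analogues.

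It follows that, in any subsequential joint limit, the conditional law of the array of the chart given $Z$ is
\[
\kappa(Z|_{J_1},\dots,Z|_{J_m}).
\]
Now take several charts, placed on disjoint families of intervals. Their arrays are independent under the reference measure. By the same argument, they are conditionally independent given $Z$.

\smallskip\emph{Adapted charts.} Say that a chart and its intervals are \emph{adapted} to $(U,U')$ if the following two conditions hold.
\begin{itemize}
\item Each component of $\eta^{-1}(U')$ that meets $\eta^{-1}(\overline U)$ contains exactly one $J_i$, there are no other intervals, and the interiors of the $J_i$ cover $\eta^{-1}(\overline U)$.
\item The $X$-list of $i$ consists, in reverse chronological order, of the indices $j\neq i$ for which there are $t\in J_j$ and $s\in J_i$ with $t<s$, $t\sim_1s$ and $\eta(s)\in\overline U$. The $Y$-lists are defined symmetrically, with time reversed.
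\end{itemize}

Suppose this is the case. By the proof of Lemma~\ref{lem:pos}(i), for large $n$ and for any edge with position in $\overline U$, the two searches of Lemma~\ref{lem:inc} end in the same piece or in a listed one. The searches of the chart then give the same answers. So the two graphs agree on these edges. By~\eqref{eq:rho}, $\rho_U$ is an explicit function of the array of the chart and of the curves $\eta|_{J_i}$. Choosing disjoint sets $U_i'\supset\overline{U_i}$, and summing over rational choices of intervals, proves (i).

\smallskip\emph{Reading the chart locally.} The field in $U'$ and the strands determine the area parametrization of each strand, and the increments of $Z$ along it. They also determine the lists. Indeed, let $t$ and $s$ be interior to two different intervals $J_j$ and $J_i$. Then ``$t<s$ and $t\sim_1s$'' is equivalent to
\[
\eta(t)=\eta(s),\qquad Z^1\ge Z^1(t)\text{ on $J_j$ after $t$},\qquad Z^1\ge Z^1(s)\text{ on $J_i$ before $s$}.
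\]
To see that these conditions suffice, note that they give $t'>t$ and $s'<s$, outside the interiors of $J_j$ and $J_i$ respectively, with $t\sim_1t'$ and $s'\sim_1s$. As no point is visited four times, we have $t=s'$, $t'=s$ or $t'=s'$, and each case gives the claim.

The order within a list is that of the matched heights, and ties are resolved by the same criterion. The identities $Z^1(t)=Z^1(s)$ determine the differences of heights within each $X$-group. The same applies to $Y$.

Thus, for fixed intervals and on the event that they are adapted, the conditional law of $\rho_U$ is given by a formula that involves only the local data and the location of each $J_i$ along its strand. By Fubini's theorem, almost surely this formula holds for Lebesgue-almost every adapted choice of intervals. These choices form a set of positive measure, which is described by the local data. The almost everywhere constant value of the formula is the function required in (ii). Its construction is covariant.
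\end{proof}

We call this function the \emph{kernel}. By (L5), we can view it as a function of the restrictions of $h$ and $\hat h$ to any neighbourhood of $\overline U$. It can be evaluated on any pair of fields whose law is locally absolutely continuous with respect to that of $(h,\hat h)$.

%=====================================================
\section{Comparison with the Liouville metric}\label{sec:compare}
%=====================================================

We work in the level-$0$ embedding, and in the disc $\UU=B(1/2,1/8)$.

\subsection{Sites}
A \emph{site} of generation $k\ge1$ is a pair $(z,r)$ with $r=100^{-k}$ and $z\in\frac r{10}\ZZ^2$. When discussing a site, we use the coordinate that sends $B(z,r)$ to the unit disc, and the fields $h(z+r\cdot)+Q\log r$ and $\hat h(z+r\cdot)$. In this coordinate, $B_t$ is the disc of radius $t$ centred at $0$. The \emph{level} of the site is the average of the first field on $\partial B_1$, divided by $\sigma$.

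To a point $x\in\UU$ we associate the nearest site of each generation. Then $x\in B_{1/10}$, and the unit disc of the next site of $x$ also lies in $B_{1/10}$.

Let $\Ann=\{1/5<|\cdot|<1/2\}$ and $\mathcal C=\partial B_{0.45}$. The \emph{rectangles} of the site are $[\frac14,\frac3{10}]\times[-\frac3{10},\frac3{10}]$ and its images under quarter turns. For a rectangle $R$, let $R^t$ be its open $t$-neighbourhood, and let $R^+=R^{1/100}$. A \emph{$c$-shortcut} is a pair $u,v$ on the two opposite long sides of some rectangle $R$ such that
\[
\rho(u,v;R)<c\,D(u,v;R^+).
\]

An event is \emph{annular} if it depends only on $h|_\Ann$ and $\rho_\Ann$, in the local coordinate. We let $\pi_\ell(E)$ be the probability of such an event at the \emph{reference site} $(z,r)=(1/2,1/4)$ of the level-$\ell$ embedding.

A site is \emph{$(H,\ell)$-standard} if its level is within $H$ of $\ell$, and the harmonic extensions of both fields from $\partial B_1$ oscillate by at most $H$ on $B_{3/4}$.

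\begin{Lemma}\label{lem:ac}
For every $H$ there is a nondecreasing function $\varphi$, with $\varphi(0+)=0$, that has the following property. Condition on both fields outside $B_1$, and on $\rho$ in any region at positive distance from $B_1$. If the site is $(H,\ell)$-standard, the conditional probability $q$ of an annular event $E$ satisfies
\[
q\le\varphi(\pi_\ell(E))\qquad\text{and}\qquad\pi_\ell(E)\le\varphi(q).
\]
The same holds with $\ell-m$ in place of $\ell$ in these inequalities, if $q$ is computed by applying the kernel to $h-m\sigma$.
\end{Lemma}
\begin{proof}
Given the fields outside $B_1$, the fields inside are independent zero-boundary GFFs plus the harmonic extensions. By Proposition~\ref{prop:local}, the conditioning on $\rho$ does not change this. Moreover, the conditional probability of $E$ given the fields is a fixed function of their restrictions to $B_{2/3}$.

Subtract $\ell\sigma$ from the first field, and a multiple of its period from the second. By the Cameron--Martin theorem, the law of the restrictions becomes equivalent to that of zero-boundary fields. The densities in both directions are bounded in $L^2$ in terms of $H$. After the same subtraction, the law that defines $\pi_\ell$ does not depend on $\ell$, and is also equivalent to that of zero-boundary fields.
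\end{proof}

The \emph{upper density} of $\Lambda\subset\ZZ$ is $\limsup_N|\Lambda\cap[-N,0]|/N$.

\begin{Lemma}\label{lem:cover}
For every $\theta>0$ there are constants $c,C,H,\eps_0>0$, independent of the tame sequence, such that the following holds.

Let $\Lambda$ have upper density at least $\theta$. For $\ell\in\Lambda$, let $E_\ell$ be an annular event with $\pi_\ell(E_\ell)\ge1-\eps_0$. For each site, let $F$ be an event of probability at least $1-\eps_0$, determined by $h$ modulo constants on $\{1/5<|\cdot|<11/2\}$. Call a site \emph{good} if it is $(H,\ell)$-standard and $E_\ell\cap F$ holds, where $\ell$ is the element of $\Lambda$ nearest to its level.

Then, along a sequence $N\to\infty$ and with probability tending to $1$, every point of $\UU$ has good sites in at least $cN$ generations $k\le CN$.
\end{Lemma}
\begin{proof}
Take $N$ such that $|\Lambda\cap[-N,0]|\ge\frac34\theta N$, and let $K=CN$. As $x$ ranges over $\UU$, its first $K$ sites form $O(100^{2K})$ different sequences. So we may ignore any event whose probability is $O(e^{-10K})$ for each sequence. Along a sequence the circles are nested. Hence, up to a bounded deterministic term, the levels $\ell_k$ form a Gaussian random walk.

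Put $u=K\log100$. In generation $K$ there are $O(e^{2u})$ sites. At each of them, the circle average of $h^0$ exceeds $(Q+2)u/2$ with probability at most $e^{-(Q+2)^2u/8}$. Since $Q>2$, we can choose $C$ so that all these sites have level below $-N$ with high probability. The levels of generation $1$ are finitely many fixed variables. Finally, for a large constant $C'$, we may assume that $\sum_{k<K}(1+|\ell_{k+1}-\ell_k|)^2\le C'N$ for all sequences.

Each sequence then crosses at least $\theta N/2$ elements of $\Lambda$. By the Cauchy--Schwarz inequality, at least $\theta^2N/(4C')$ of its steps cross such an element. At most $C'N/H_1^2$ steps are longer than $H_1$. So, for suitable $c$ and $H_1$, at least $4cN$ of its levels are within $H_1$ of $\Lambda$.

We now apply (L2) to $h^0$ and to $\hat h$, around one point of $\UU$ for each sequence, with $a=10$. The term $-\gamma\log|\cdot|$ is deterministic and has bounded oscillation. If $H\ge H_1$ is large and $\eps_0$ is small, the two oscillation bounds and the event $F$ fail in at most $2cN$ generations in total.

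It remains to treat the events $E_\ell$. At the $k$th site of a sequence, condition on the fields outside its unit disc and on $\rho$ in the previous annuli. This defines a filtration, and the event $E_\ell$ of the $k$th site is measurable at the next stage. By Lemma~\ref{lem:ac}, at a standard site it fails with conditional probability at most $\varphi(\eps_0)$. So the probability of more than $cN$ such failures is at most $2^K\varphi(\eps_0)^{cN}$. This is below $e^{-10K}$ if $\eps_0$ is small.
\end{proof}

In particular, almost surely, every compact subset of $\UU$ is covered by the discs $B_{1/10}$ of finitely many good sites, and these sites can be chosen arbitrarily small.

\subsection{Upper and lower bounds}
In both proofs below, we take for $F$ the following event, where $\ell'$ is the level of the site and $A$ is large:
\begin{equation}\label{eq:F}
\begin{gathered}
\text{paths in $\Ann$ of diameter at least $1/100$ have $D$-length at least $2^{\ell'/d}/A$,}\\
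\text{and $\mathcal C$ has diameter at most $A2^{\ell'/d}$ for $D(\cdot,\cdot;\Ann)$.}
\end{gathered}
\end{equation}
We also use an elementary fact. If finitely many open discs have a connected union, then the boundaries of those that are maximal under inclusion form a connected set.

\begin{Proposition}\label{prop:upper}
Suppose that, for some $t$, the set $\Lambda=\{\ell: a(2^\ell)\le t\,2^{\ell/d}\}$ has positive upper density. Then $\rho\le CD$ in $\UU$, for some constant $C$.
\end{Proposition}
\begin{proof}
Let $E_\ell$ be the event that $\mathcal C$ has diameter at most $A'a(2^\ell)$ for $\rho(\cdot,\cdot;\Ann)$. In the level-$\ell$ embedding, the law of $\eta(2^\ell\,\cdot)$ does not depend on $\ell$. Choose a small $\eps\in2^{\ZZ}$ and a large $T$. With high probability, the cells $\eta(2^\ell[i\eps,(i+1)\eps])$ that meet $\mathcal C$ lie in $\Ann$ and satisfy $|i|\le T$. The diameter of $\mathcal C$ is then at most the sum of the corresponding variables $\Delta$. By~\eqref{eq:mom}, we have $\pi_\ell(E_\ell)\ge1-\eps_0$ for all $\ell$, provided $A'$ is large.

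Let $P$ be a path of finite $D$-length from $x$ to $y$ in an open set $V\subset\UU$. Cover it by very small good sites. Starting from $x$, choose a good site whose disc $B_{1/10}$ contains the current point, follow $P$ until it hits the circle $\mathcal C$ of that site, and repeat. The process stops after finitely many steps, near $y$.

At a site of level $\ell'$, the portion of $P$ that we follow has $D$-length at least $2^{\ell'/d}/A$. The circle has $\rho$-diameter at most $A't\,2^{H/d}2^{\ell'/d}$. The discs bounded by these circles have a connected union. Hence some points near $x$ and $y$ are at $\rho(\cdot,\cdot;V)$-distance at most $AA't\,2^{H/d}$ times the length of $P$. We let the sites shrink, and conclude by continuity.
\end{proof}

Let $\eps_1$ be the constant $\eps_0$ of Lemma~\ref{lem:cover} for $\theta=1/2$.

\begin{Proposition}\label{prop:lower}
Let $c'>0$. Suppose that the set of $\ell$ such that $\pi_\ell(\text{there is a $c'$-shortcut})\le\eps_1$ has upper density at least $1/2$. Then $\rho\ge c'D$ in $\UU$.
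\end{Proposition}
\begin{proof}
Let $E_\ell$ be the absence of $c'$-shortcuts. Let $c_*\ge0$ be the largest number, possibly random, such that $\rho(\cdot,\cdot;V)\ge c_*D(\cdot,\cdot;V)$ for all open $V\subset\UU$. Suppose that $c_*<c'$.

Take discrete paths $\pi_n$ from $x$ to $y$ in a compact subset of $V$, with lengths $O(a_n)$. Cover this compact set by finitely many very small good sites. Starting from the beginning of $\pi_n$, choose a good site whose disc $B_{1/10}$ contains the current position. Follow the path until it leaves the square $[-\frac3{10},\frac3{10}]^2$, and repeat.

Each completed portion ends with a crossing of one of the four rectangles between its long sides, up to errors $o(1)$. By~\eqref{eq:F} and the absence of shortcuts, such a crossing has length at least a positive constant times $a_n$. So the number of portions is bounded. Along a subsequence, the sites and rectangles used are fixed, and the endpoints of the $j$th crossing converge to points $u_j,v_j$.

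We use the constant $c'$ on the crossings and the constant $c_*$ on the rest of the path. With the triangle inequality, this gives
\[
\liminf|\pi_n|/a_n\ \ge\ c_*D(x,y;V)+(c'-c_*)\sum_jD(u_j,v_j;V).
\]
By~\eqref{eq:F}, the $j$th circle $\mathcal C$ has $D$-diameter at most $A^2D(u_j,v_j;V)$. The discs bounded by these circles have a connected union, which contains $x$ and comes close to $y$. So the sum is at least $A^{-2}D(x,y;V)-o(1)$ as the sites shrink. Thus $c_*$ can be replaced by $c_*+(c'-c_*)/A^2$, a contradiction.
\end{proof}

%=====================================================
\section{Rigidity}\label{sec:rigid}
%=====================================================

\begin{Theorem}\label{thm:rigid}
Suppose that $\rho\le CD$ in $\UU$ for some constant $C$, and let $C_*$ be the least such constant. Then $\rho=C_*D$ on the whole cone.
\end{Theorem}

We shall show that a geodesic of $D$ can be diverted through any shortcut at a bounded cost in probability. If shortcuts were frequent, geodesics would therefore spend a fixed proportion of their length in them, and $C_*$ could be lowered. We fix $0<c'<C_*$; if $C_*=0$, only Section~\ref{sec:endrigid} is needed.

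\subsection{Diverting a geodesic}
Fix two points $x,y$, and a site such that $x,y\notin\overline{B_6}$. Let $W=e^{\gamma\bar h/d}$, where $\bar h$ is the average of the field on $\partial B_5$, in the local coordinate. In this subsection, lengths are measured in units of $W$.

The site is \emph{$A$-regular} if both of the following hold.
\begin{itemize}
\item Every path in $B_5$ of Euclidean diameter $t$ has length at least $t^{\chi'}/A$.
\item $D(p,p';B(p,2|p-p'|))\le A|p-p'|^\chi$ for all $p,p'\in B_4$ with $|p-p'|\le1/2$.
\end{itemize}
By~\eqref{eq:holder}, this has probability close to $1$ for large $A$, uniformly over the sites.

Write $D^{\rm out}$ for the internal metric of the complement of $\overline{B_1}$, and put $L_0=D(x,B_2)+D(y,B_2)$. The site is \emph{exposed} if
\[
D^{\rm out}(x,y)\ge L_0+D(\partial B_{3/2},\partial B_2).
\]
This event depends only on the field outside $B_1$. It holds as soon as a geodesic from $x$ to $y$ meets $B_1$.

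\begin{Lemma}\label{lem:force}
Given $A$, there exist $\zeta,g>0$, a positive integer $m$, and a finite set $\mathcal F$ of smooth functions supported in $B_{5/2}$, with the following property.

Suppose that the site is $A$-regular and exposed. Let $u_0,v_0$ belong to fixed $\zeta/4$-nets of the two long sides of a rectangle $R$. Then there is $f\in\mathcal F$, equal to $-m\sigma$ near $R$, such that every geodesic of $D'=D_{h+f}$ from $x$ to $y$ has a segment in $B_1$ whose endpoints $u',v'$ satisfy
\begin{equation}\label{eq:gain}
C_*D'(u',v')-C_*D'(u',u;B_3)-C_*D'(v,v';B_3)-c'2^{-m/d}D(u,v;R^+)\ge g
\end{equation}
for all $u,v$ on these sides within distance $\zeta/4$ of $u_0,v_0$ respectively.
\end{Lemma}
\begin{proof}
Put $\kappa_0=2^{-\chi'}/A$. By regularity there is $\delta>0$ such that points of $B_{2.1}\setminus B_{1.9}$ at Euclidean distance less than $\delta$ are at $D^{\rm out}$-distance less than $\kappa_0/2$. Let $p_1,p_2\in\partial B_2$ be points closest to $x$ and $y$ for $D$. Since the site is exposed, $D^{\rm out}(p_1,p_2)\ge\kappa_0$. Hence $|p_1-p_2|\ge\delta$.

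\smallskip\emph{The function $f$.} We choose, in this order, a small $\zeta$, a large $m$, and a small width $\omega$. Put $\lambda=2^{-m/d}$.

Join a point of $\partial B_2$ within $\omega/2$ of $p_1$ to the point that faces $u_0$ at distance $\zeta/2$ from $R$. Join $p_2$ to $v_0$ in the same way. We take the two curves radial outside $B_{3/2}$, and straight and perpendicular to the long sides inside $R^+$. Their mutual distance can be bounded below in terms of $\delta$ alone, and they can be chosen from a finite family. Let $T_1,T_2$ be their closed $2\omega$-neighbourhoods, called the \emph{tubes}.

Let $f=f_R+f_T$, where both terms are nonpositive and chosen as follows.
\begin{itemize}
\item The function $f_R$ equals $-m\sigma$ on $R^\zeta$, is nowhere smaller, and is supported in $\overline{R^{2\zeta}}$.
\item The function $f_T$ is supported in the tubes. It is so negative on the $\omega$-neighbourhoods of the two curves that each curve has internal $D'$-diameter at most $\lambda\zeta$ in its neighbourhood.
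\end{itemize}
We require $A(4\omega)^\chi\le\lambda\zeta$. As $D'\le D$, each tube then has diameter $O(\lambda\zeta)$ for $D'(\cdot,\cdot;B_3)$. By regularity, only finitely many functions $f$ are needed.

\smallskip\emph{The geodesic meets both tubes.} Going through $T_1$, $R^\zeta$ and $T_2$ gives
\[
D'(x,y)\le L_0+C_1\lambda,\qquad C_1=C_1(A,\zeta).
\]
Let $P$ be a $D'$-geodesic. If it avoided $\overline{B_{2+2\omega}}$, its length would be at least $D^{\rm out}(x,y)\ge L_0+\kappa_0$, which is impossible for small $\lambda$.

Let $p_1',p_2'$ be its first and last points in this disc, and let $P'$ be the part between them. The two remaining parts have total length at least $L_0-2\lambda$. So $P'$ has $D'$-length at most $(C_1+2)\lambda$, which is less than $\zeta^{\chi'}/A$ for large $m$. Therefore
\begin{equation}\label{eq:short}
\text{every subpath of $P'$ that avoids the support of $f$ has diameter less than $\zeta$.}
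\end{equation}
The two remaining parts also have total length at most $L_0+C_1\lambda$. Since the site is exposed, $D^{\rm out}(p_1',p_2')\ge\kappa_0-C_1\lambda\ge\kappa_0/2$. Hence $|p_1'-p_2'|\ge\delta$.

By~\eqref{eq:short}, $P'$ meets a tube within distance $\zeta$ of $p_1'$, and also within distance $\zeta$ of $p_2'$. The part of one tube within distance $\zeta$ of $\partial B_2$ has diameter $O(\zeta)$, which is less than $\delta$. So the two tubes met are different.

\smallskip\emph{The segment.} Take a subpath of $P'$ that joins $u'\in T_1$ to $v'\in T_2$ and otherwise avoids the tubes. By~\eqref{eq:short}, it stays within distance $3\zeta$ of $R$. So $u'$ and $v'$ lie within $O(\zeta)$ of $u_0$ and $v_0$. On this subpath $f\ge-m\sigma$, and thus
\[
D'(u',v')\ge\lambda D(u',v';R^+)\ge\lambda\bigl(D(u,v;R^+)-O(A\zeta^\chi)\bigr).
\]
On the other hand, we can go from $u'$ to $u$ through the tube and then inside $R^\zeta$. This gives $D'(u',u;B_3)=O(\lambda\zeta+\lambda A\zeta^\chi)$, and similarly for $v$. Finally, $D(u,v;R^+)\ge20^{-\chi'}/A$. So, for small $\zeta$, the left-hand side of~\eqref{eq:gain} is at least $g:=\frac12\lambda(C_*-c')20^{-\chi'}/A$.
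\end{proof}

\subsection{Shortcuts are rare}

\begin{Proposition}\label{prop:rare}
For every $q_0>0$, the set $\Lambda$ of levels $\ell$ such that $\pi_\ell(\text{there is a $c'$-shortcut})\ge q_0$ has upper density zero.
\end{Proposition}
\begin{proof}
Suppose that its upper density is $\theta>0$, and take $H$ and $\eps_0$ from Lemma~\ref{lem:cover}.

\smallskip\emph{Choice of constants.} By Lemma~\ref{lem:ac}, there is $q_1>0$ with the following property, for every integer $m$. At an $(H,\ell)$-standard site with $\ell\in\Lambda+m$, the field $h-m\sigma$ has a $c'$-shortcut with conditional probability at least $4q_1$.

Choose $A$ so that $A$-regularity fails with probability at most $q_1\eps_0/2$. Take $\zeta,g,m,\mathcal F$ from Lemma~\ref{lem:force}. Then choose $A'$ so that the bounds $|(h,f)_\nabla|\le A'$, for all $f\in\mathcal F$, fail with probability at most $q_1\eps_0/2$. Here $(\cdot,\cdot)_\nabla$ is the Dirichlet inner product. Call a site \emph{controlled} if it is $A$-regular and satisfies these bounds.

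Let $F$ be the event that the site is controlled with conditional probability at least $1-q_1$, given $h$ outside $B_1$. By Markov's inequality, $\PP(F)\ge1-\eps_0$. By the Markov property of the field, $F$ is of the type allowed in Lemma~\ref{lem:cover}. We define good sites by applying that lemma to $\Lambda+m$ and $F$, with trivial events $E_\ell$. Being good then depends only on the two fields outside $B_1$.

\smallskip\emph{One site.} Fix a disc $V$ with closure in $\UU$, and distinct points $x,y\in V$. Let
\[
\Xi=\bigl(D(x,y),\ D(x,\partial V),\ \rho(x,y;V)\bigr).
\]
Let $\Psi\ge0$ be a bounded, uniformly continuous function of this triple, which vanishes unless $D(x,y)<D(x,\partial V)$.

We consider the sites $\mathsf s$ with $\overline{B_6}\subset V\setminus\{x,y\}$. Let $\Xi_{\mathsf s}$ be the same triple when $\overline{B_4}$ is collapsed to a point, and put $\Psi_{\mathsf s}=\Psi(\Xi_{\mathsf s})$. This variable is determined by $h$ outside $B_3$ and by $\rho$ in $V\setminus\overline{B_3}$. The triples $\Xi_{\mathsf s}$ and $\Xi$ differ by at most the diameters of $\overline{B_4}$ for the metrics involved. So, almost surely, $\Psi_{\mathsf s}\to\Psi(\Xi)$ uniformly as the generation tends to infinity.

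Say that the site \emph{gains} if every $D$-geodesic from $x$ to $y$ has a segment in $B_1$ whose endpoints satisfy
\[
C_*D(u',v')-\rho(u',v';V)\ge gW .
\]
We claim that
\begin{equation}\label{eq:onesite}
\EE\bigl[W\Psi_{\mathsf s}\one_{\text{good and exposed}}\bigr]\le C_2\,\EE\bigl[W\Psi_{\mathsf s}\one_{\text{gains}}\bigr],
\end{equation}
where $C_2$ does not depend on $\mathsf s,V,x,y$ or $\Psi$.

Condition on the fields outside $B_1$, at a good and exposed site. With conditional probability at least $2q_1$, the kernel of $h-m\sigma$ gives probability at least $2q_1$ to the existence of a shortcut. With conditional probability at least $q_1$, the site is controlled as well. In this case there is a choice of $(R,u_0,v_0)$ for which the kernel gives probability at least $q_2$ to a shortcut within $\zeta/4$ of $(u_0,v_0)$. Here $q_2>0$ depends only on $q_1$ and $\zeta$.

Let $\mathcal E_f$ be the event that all this occurs and that $f$ is the function given by Lemma~\ref{lem:force}. Let $\psi$ be the conditional expectation of $W\Psi_{\mathsf s}$ given both fields. By Proposition~\ref{prop:local}, $\psi$ depends only on the fields outside $B_{5/2}$. So the left-hand side of~\eqref{eq:onesite} is at most $q_1^{-1}\sum_f\EE[\psi\one_{\mathcal E_f}]$.

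Now replace $h$ by $h+f$. This leaves $\psi$ unchanged. Near $R$, the new field equals $h-m\sigma$, so it has the same kernel there. The law of $h+f$ is equivalent to that of $h$, so the bound $\rho\le C_*D$ still holds almost surely for the new field. By~\eqref{eq:gain}, any shortcut near $(u_0,v_0)$ then makes the site gain. Given the fields, such a shortcut is independent of $\Psi_{\mathsf s}$, by Proposition~\ref{prop:local}(i). The Cameron--Martin formula therefore gives
\[
\EE\bigl[W\Psi_{\mathsf s}\one_{\text{gains}}\bigr]\ \ge\ q_2\,e^{-A'-(f,f)_\nabla/2}\ \EE[\psi\one_{\mathcal E_f}].
\]
Since $\mathcal F$ is finite, this proves~\eqref{eq:onesite}.

\smallskip\emph{Summing over the sites.} Fix a geodesic $P$ from $x$ to $y$. The sites of one generation split into a bounded number of classes, within each of which the unit discs are disjoint. Hence, for each generation,
\[
\sum_{\mathsf s}W\one_{\text{gains}}\le C\,D(x,y).
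\]
If $P\subset V$, we can use $\rho\le C_*D$ between the gaining segments of one class. This gives the better bound
\[
\sum_{\mathsf s}W\one_{\text{gains}}\le C\bigl(C_*D(x,y)-\rho(x,y;V)\bigr).
\]
By dominated convergence, the right-hand sides of~\eqref{eq:onesite} for generation $k$ add up to at most
\begin{equation}\label{eq:rhs}
C\,\EE\bigl[\Psi(\Xi)\bigl(C_*D(x,y)-\rho(x,y;V)\bigr)\bigr]+o(1),\qquad k\to\infty.
\end{equation}

At a good site, the circle $\partial B_2$ has $D^{\rm out}$-diameter $O(AW)$. Indeed, this bound depends only on the field outside $B_1$, and holds with positive conditional probability. So the part of $P$ inside $B_1$ has length $O(AW)$. If this part is non-empty, the site is exposed.

We now sum over the generations $cN/2\le k\le CN$, with $c$, $C$ and $N$ as in Lemma~\ref{lem:cover}. With high probability, every point of $P\cap\UU$ has good sites in at least $cN/2$ of these generations. If $P\subset V$, these sites belong to our family, except for points very close to $x$ or $y$. Therefore, on this event,
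\[
\sum_{k}\sum_{\mathsf s}W\one_{\text{good and exposed}}\ \ge\ c''N\bigl(D(x,y)-o(1)\bigr)
\]
for some constant $c''>0$. Combining this with~\eqref{eq:onesite}, \eqref{eq:rhs} and Fatou's lemma gives
\[
g'\,\EE\bigl[\Psi(\Xi)D(x,y)\bigr]\le\EE\bigl[\Psi(\Xi)\bigl(C_*D(x,y)-\rho(x,y;V)\bigr)\bigr],
\]
where $g'>0$ does not depend on $V,x,y$ or $\Psi$.

As $\Psi$ is arbitrary, we obtain $\rho(x,y;V)\le(C_*-g')D(x,y)$ almost surely on the event $D(x,y)<D(x,\partial V)$. This holds simultaneously for all rational $V,x,y$. Cutting any path into short pieces, and using continuity, we get $\rho\le(C_*-g')D$ in $\UU$. This contradicts the definition of $C_*$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rigid}}\label{sec:endrigid}
Apply Proposition~\ref{prop:rare} with $q_0=\eps_1$, and then Proposition~\ref{prop:lower}. We obtain $\rho\ge c'D$ in $\UU$ for every $c'<C_*$. Hence $\rho=C_*D$ in $\UU$.

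This identity is a property of the kernel. It says that, for almost every local configuration of the two fields, the kernel is the Dirac mass at $C_*D$. By covariance and absolute continuity, it therefore holds on small discs in the punctured unit disc of every level-$\ell$ embedding. These discs cover the cone minus its origin.

It remains to pass from small discs to an arbitrary open set. For the upper bound, cut a continuum path into pieces that lie in such discs. For the lower bound, we may assume $C_*>0$. Cut a discrete path of length $O(a_n)$ at its successive exits from slightly smaller discs. Each piece has length at least a constant times $a_n$, so their number is bounded, and we can pass to the limit in each of them. In both arguments, we first remove the part of the path between its first and last visits to a small neighbourhood of the origin. By continuity of $\rho$ and $D$, the resulting error vanishes as this neighbourhood shrinks. \qed

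%=====================================================
\section{The scaling limit: proof}\label{sec:proof}
%=====================================================

\subsection{Unconstrained walks}
Call a tame sequence \emph{Liouville} if its limit satisfies $\rho=C_*D$ for some constant $C_*$.

\begin{Lemma}\label{lem:bounds}
There are constants $0<c_0<C_0$, depending only on the weights, such that every Liouville sequence satisfies
\[
c_0\,C_*s^{1/d}\le a(s)\le C_0\,C_*s^{1/d}\qquad(s\in2^\ZZ).
\]
In particular, $C_*\ge1/C_0$.
\end{Lemma}
\begin{proof}
We have $\Delta([0,s])\ge C_*D(\eta(0),\eta(s))$. By (L1) and (L3), the right-hand side has the law of $C_*s^{1/d}D(\eta(0),\eta(1))$. The lower bound follows from~\eqref{eq:mom}.

For the upper bound, let $j$ be a power of $2$. Cut $[0,s]$ into $j$ equal intervals $J_i$, with midpoints $t_i$, and set
\[
Y_s=\sum_{i<j}D\bigl(\eta(t_i),\eta(t_{i+1});\ \mathrm{int}\,\eta(J_i\cup J_{i+1})\bigr).
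\]
By (L4) this variable is finite, and it has the law of $s^{1/d}Y_1$. Discrete paths in the interior of $\eta(J_i\cup J_{i+1})$ only use times in $n(J_i\cup J_{i+1})$. Hence
\[
\Delta([0,s])\le C_*Y_s+4\max_i\Delta(J_i).
\]
By the definition of $a_m$, the left-hand side is at least $a(s)$ with probability at least $1/2$. Using~\eqref{eq:mom} with $p=2/\beta$, we get
\[
a(s)\le C(j)\,C_*s^{1/d}+Cj^{\beta/2}a(s/j).
\]
Choose $j$ such that $Cj^{\beta/2}\le j^\beta/2$, and iterate. The remainder tends to $0$ because the sequence is tame. The geometric series converges because $\beta<1/d$.
\end{proof}

\begin{Proposition}\label{prop:all}
We have $a_m\le C(m/n)^\beta a_n$ for all $1\le m\le n$. Every sequence of integers tending to infinity has a Liouville subsequence.
\end{Proposition}
\begin{proof}
\emph{One Liouville sequence.} For every $\eps>0$, Lemma~\ref{lem:mom} shows that $a_m/m^{1/d-\eps}$ is unbounded along the powers of $2$. So it has infinitely many record values. Choosing such records while letting $\eps\to0$ slowly, we obtain a tame sequence $(n_k)$ of powers of $2$ with $a(s)\le s^{1/d}$ for $s\le1$. By Proposition~\ref{prop:upper} and Theorem~\ref{thm:rigid}, it is Liouville after extraction.

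\smallskip\emph{Stable scales.} Let $L$ be a power of $2$ such that $(C_0/c_0)L^{-1/d}<L^{-\beta}$. Choose $T$ and $\eps$ so that the following holds with probability at least $1-\eps_1/3$, at the reference site of the level-$0$ embedding. The annulus $\Ann$ is visited only during $[-T,T]$, and each cell $\eta([i\eps,(i+1)\eps])$ that meets it has diameter less than $1/1000$ in the local coordinate.

Given $c>0$, call a power of two $m$ \emph{stable} if it satisfies the following two conditions.
\begin{enumerate}
\item[(a)] $a_{m/L}\le L^{-\beta}a_m$.
\item[(b)] With probability at least $1-\eps_1/3$, no path of length at most $c\,a_m$ whose edges have times in $[-Tm,Tm]$ uses edges from seven of the intervals $[i\eps m,(i+1)\eps m)$.
\end{enumerate}
We can choose $c$ so that, along any Liouville sequence of powers of $2$ and for any fixed $s\in2^\ZZ$, the integer $sn$ is eventually stable. Indeed, (a) follows from Lemma~\ref{lem:bounds}. If the event in (b) fails infinitely often, then seven cells $\eta(s[i\eps,(i+1)\eps])$ with $|i|\le T/\eps+1$ contain points at mutual $D$-distances at most $cC_0s^{1/d}$. The probability of this does not depend on $s$. It tends to $0$ with $c$, because no point belongs to seven cells.

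\smallskip\emph{The induction.} We claim the following. Let $n\to\infty$ be a sequence of powers of $2$ such that, for each fixed $\ell<0$, the integer $2^\ell n$ is eventually stable. Then it has a Liouville subsequence.

By (a), the sequence is tame after extraction. Fix $\ell<0$. In the level-$\ell$ embedding, the event that defines $T$ and $\eps$, with times multiplied by $2^\ell$, has probability at least $1-\eps_1/3$. On this event, any path that crosses a rectangle meets at least seven cells. So (b) and Fatou's lemma show that, with $\pi_\ell$-probability at least $1-2\eps_1/3$,
\[
\rho(u,v;R)\ge c\,a(2^\ell)
\]
for all rectangles $R$ and all $u,v$ on their opposite long sides. With $\pi_\ell$-probability at least $1-\eps_1/3$, we also have $D(u,v;R^+)\le A2^{\ell/d}$ for all these pairs, where $A$ is a constant.

Suppose that, for every $t$, the set $\{\ell:a(2^\ell)>t\,2^{\ell/d}\}$ has upper density at least $1/2$. Proposition~\ref{prop:lower} then gives $\rho\ge(ct/A)D$ for every $t$, which contradicts the finiteness of $\rho$. So, for some $t$, the complementary set has positive upper density. Proposition~\ref{prop:upper} and Theorem~\ref{thm:rigid} now prove the claim.

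Suppose that infinitely many powers of $2$ are not stable, and let $n_k'$ be the first of them that is at least $n_k$. Since $(n_k)$ is Liouville, $n_k'/n_k\to\infty$. So the claim applies to $(n_k')$. Hence $n_k'$ is stable along a subsequence, a contradiction.

All large powers of $2$ are therefore stable. The first assertion follows from (a), the monotonicity of $a_m$, and Lemma~\ref{lem:mom}. By the claim, the second assertion holds for sequences of powers of $2$.

\smallskip\emph{General sequences.} Choose powers of two $n''$ such that $n/n''\to\lambda\in[1,2]$ along a subsequence. We may assume that $(n'')$ is Liouville, that $(n)$ is tame, and that $a_n/a_{n''}$ converges. Using $n$ rather than $n''$ as the unit of time replaces $Z$ by $\lambda^{-1/2}Z(\lambda\,\cdot)$. This subtracts $\gamma^{-1}\log\lambda$ from the field, and multiplies $D$ by $\lambda^{-1/d}$. So $(n)$ is Liouville too.
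\end{proof}

The last paragraph also shows the following. If $n'/n\to\lambda$, and both sequences are Liouville with constants $C_*'$ and $C_*$, then
\begin{equation}\label{eq:rv}
\frac{C_*'\,a_{n'}}{C_*\,a_n}\to\lambda^{1/d}.
\end{equation}

\subsection{Walks confined to the quadrant}\label{sec:finite}
We now condition the walk to be an excursion of length $n$. We fix a Liouville sequence with $\iota\mid2n$, with constant $C_*$.

\smallskip\emph{Tightness.} Let $1\le m\le n/4$, and let $\mathcal E$ be an event that depends on the steps $m+1,\dots,\lfloor n/2\rfloor$. An excursion must stay in the quadrant during its first $m$ steps. During its second half, it must stay in the quadrant and return to the origin. By~\eqref{eq:cone} and time reversal,
\[
\PP(\mathcal E\mid\text{excursion})\le Cn^4\,m^{-3/2}\,\PP(\mathcal E)\,n^{-5/2}=C(n/m)^{3/2}\,\PP(\mathcal E).
\]
Together with Lemma~\ref{lem:mom} and Proposition~\ref{prop:all}, this gives, under the conditioned law,
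\[
\|\Delta(m,2m)\|_p\le C_p\,(m/n)^{\beta-3/(2p)}\,a_n .
\]
The first step can be treated in the same way, since it is $O(\log n)$ in every $L^p$. Take $p$ large, and sum over dyadic values of $m$. We obtain $\|\Delta(0,\eps n)\|_p\le C_p\eps^{\beta/2}a_n$ for large $n$. The same bound holds at the other end of the walk.

Similarly, the steps taken in $[\eps n,(1-\eps)n]$ have a bounded density with respect to their unconditioned law. It follows that $\diam(M_n)/a_n$ is bounded in every $L^p$. It also follows that the functions $\mathrm{dist}_n/a_n$ are tight on $[0,1]^2$, with continuous limits.

\smallskip\emph{Identification of the limit.} Pass to an almost surely convergent subsequence, and let $(h,\eta)$ be the decorated sphere encoded by the limiting excursion $Z$. Lemma~\ref{lem:pos} holds with the spherical metric. The only new edges to consider are those incident to the source, the sink or the outer face. They satisfy $X_k=0$ or $Y_k=0$, so their rescaled times tend to $0$ or $1$, and their positions tend to $\infty$. We can thus define $\rho$ as before. By Lemma~\ref{lem:pos}(ii),
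\[
\mathrm{dist}_n(s,t)/a_n\to\rho(\eta(s),\eta(t);\mathbb S)
\]
uniformly in $s$ and $t$.

Consider the restriction of the excursion to $[\eps n,(1-\eps)n]$. Its law has a density with respect to that of the unconditioned walk started from the counting measure. This density is the product of the indicator of staying in the quadrant and of two probabilities, which correspond to the initial and final parts. By~\eqref{eq:cone}, after normalization it converges to a bounded and almost everywhere continuous function of the rescaled path.

So the proof of Proposition~\ref{prop:local} applies, with the same laws $\kappa$. It gives the conditional law of the arrays given $Z|_{[\eps,1-\eps]}$ for every small $\eps$, and hence given $Z$. Thus, on bounded open sets, the conditional law of $\rho$ is given by the same kernel as on the cone.

By (L3) and Section~\ref{sec:endrigid}, we have $\rho=C_*D$ on small discs that avoid the three marked points. The last paragraph of that section extends this identity to the whole sphere. Therefore $\mathrm{dist}_n/a_n$ converges to $C_*D(\eta(\cdot),\eta(\cdot))$, jointly with the walk.

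\begin{proof}[Proof of Theorem~\ref{thm:main}]
By the moment bounds, $\diam(\mathbb S,D)$ has all its moments finite, and $b_n/a_n\to C_*>0$ along the sequence above. So the limit of $(Z_n,\mathrm{dist}_n/b_n)$ is the one stated in the theorem. By Proposition~\ref{prop:all}, every sequence has a subsequence to which this applies. This proves the first assertion, and~\eqref{eq:rv} gives the last one.

Every vertex other than the sink is the lower endpoint of an edge. The vertices other than the source and the sink are in bijection with the SE steps. The empirical measure of the rescaled times of these steps converges to the Lebesgue measure on $[0,1]$. Indeed, deviations are exponentially unlikely for the unconditioned walk, while the conditioning has probability of order $n^{-4}$. Since $\eta$ sends the Lebesgue measure to the area measure, the Gromov--Hausdorff--Prokhorov convergence follows from the uniform convergence.
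\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:diam}]
The sequence $b_n$ is regularly varying with index $1/d$, and $\diam(M_n)/b_n$ is bounded in every $L^p$. This gives the first two claims.

When $w_r\equiv1$, erasing the two outer edges of $M_n$ gives a uniform bipolar orientation with $n-1$ edges~\cite[Cor.~2.2]{BFR}. Each erased edge can be bypassed along the adjacent inner face. So distances change by at most the largest face degree, which is $O(\log n)$ in every $L^p$ by~\eqref{eq:cone} and the exponential tails of the steps.
\end{proof}

%=====================================================
\section{Complements and final comments}\label{sec:final}
%=====================================================

\subsection{The normalization}
Theorem~\ref{thm:main} shows that $b_n/n^{1/d}$ is slowly varying. We have not proved that it converges. Nor do we obtain the value of $d$, which is defined through the continuum model. The exponent enters the proof at one point only: the volume estimate (L6) provides the record scales from which the induction of Proposition~\ref{prop:all} starts.

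\subsection{Other families of maps}
Sections~\ref{sec:compare} and~\ref{sec:rigid} do not use the bijection. They only require the moment bound~\eqref{eq:mom}, the description of $\rho$ by discrete paths, and Proposition~\ref{prop:local}. These properties come from two features of the model: the steps of the encoding walk are independent, and incidences are found by the searches of Lemma~\ref{lem:inc}. Other bijections, such as the one for Schnyder woods, have similar features, and it seems likely that the method applies to them. We have not checked the details.

\end{document}
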